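\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\ba}{\backslash}
\newcommand{\bH}{\mathbb H}
\newcommand{\bS}{\mathbb S}
\newcommand{\br}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\BMS}{m^{\operatorname{BMS}}}
\newcommand{\PS}{\mu_H^{\operatorname{PS}}}

\begin{document}
\title[Counting beyond the Lax--Phillips bound]{Counting orbits of geometrically finite groups beyond the Lax--Phillips bound in all dimensions}
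\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G<G=\operatorname{SO}(n,1)^\circ$ be geometrically finite with critical exponent $\delta>(n-1)/2$. Mohammadi and Oh counted discrete $\G$-orbits in $H\ba G$, for $H$ trivial, symmetric or horospherical, with an unspecified power saving. For smooth angular data and a sharp radial cutoff we obtain explicit savings, uniformly over subgroups of finite index. Apart from a term due to cusps when $H$ is symmetric, they exceed the saving of Lax and Phillips for balls, in every dimension and for every $\G$ of infinite covolume. For balls, bisectors and quadrics the error is $O(T^{(n-1)/2+\e})$, against a leading term of order $T^\delta$, if $n=2$ and $\delta\le0.78$, if $n=3$ and $\delta\le\sqrt2$, and for any $n$ if $\G$ is convex cocompact and $\delta\le\frac{n-1}2+\frac1{10}$.
\end{abstract}

\maketitle
\tableofcontents

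\section{Introduction}
Fix $n\ge2$ and a torsion-free geometrically finite subgroup $\G$ of $G=\operatorname{SO}(n,1)^\circ$ whose critical exponent $\delta$ exceeds $(n-1)/2$. Zariski density is not assumed. If $\G_0<\G$ has finite index, the Laplace spectrum of $\G_0\ba\bH^n$ below $(n-1)^2/4$ consists of finitely many eigenvalues $s_j(n-1-s_j)$ of finite multiplicity, where $\delta=s_0>s_1>\cdots>(n-1)/2$ (\cite{LP}, \cite{GM}).

We use the notation of \cite{MO}. The groups $K$ and $M$ are the stabilizers of $o\in\bH^n$ and of a unit vector $X_0$ at $o$, and $\{a_t\}$ gives the geodesic flow. The Patterson--Sullivan, Bowen--Margulis--Sullivan and skinning measures are $\nu_o$, $\BMS$ and $\PS$.

Let $H$ be trivial, symmetric or horospherical. Suppose that $[e]\G$ is discrete in $H\ba G$ and, in the symmetric case, that $|\PS|<\infty$. Under a spectral gap hypothesis on $L^2(\G\ba G)$, Mohammadi and Oh \cite[Theorem 1.12]{MO} proved that
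\begin{equation}\label{mo}
\#([e]\G\cap\mathcal B_T)=\mathcal M(\mathcal B_T)+O(\mathcal M(\mathcal B_T)^{1-\eta_0})
\end{equation}
for Zariski dense $\G$, effectively well-rounded families $\mathcal B_T$, an explicit measure $\mathcal M$ and some $\eta_0>0$. Kelmer, Khalil and Sarkar \cite{KKS} have since shown that the spectral hypothesis always holds. Our subject is the size of $\eta_0$.

\begin{dfn}\label{exp}
Put $\alpha=\delta-\frac{n-1}2$ and $\theta=\delta-\eta$, where $\eta$ is the largest of the following numbers that applies to $\G$:
\begin{enumerate}
\item $\eta=\dfrac{\alpha}{1+\alpha}$, with no condition;
\item $\eta=\min\Big\{\alpha,\ \dfrac{2\alpha}{n-1},\ \dfrac{\delta}{\delta+2}\Big\}$, if $\delta>n-2$;
\item $\eta=\alpha$, if $\alpha\le\frac1{10}$ and no cusp of $\G$ has rank greater than $\delta$.
\end{enumerate}
\end{dfn}

\subsection{Counting in bisectors of $G$}
Write $\bS=\partial\bH^n$ and $|g|=\dist(o,go)$. Let $g^+,g^-\in\bS$ be the endpoints of the rays from $o$ through $go$ and $g^{-1}o$, chosen arbitrarily if $go=o$.

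\begin{thm}\label{A}
Let $\mathcal F$ be a bounded subset of $C^\infty(\bS,\br)$ and let $\theta<\sigma<\delta$. For $f_1,f_2,\psi_1,\psi_2\in\mathcal F$ put
$$\ell_0(g)=|g|+f_1(g^+)+f_2(g^-),\qquad\psi(g)=\psi_1(g^+)\psi_2(g^-).$$
For every $\G_0<\G$ of finite index and every $\g_0\in\G$ there are numbers $c_j$ such that, for all $T>0$,
$$\sum_{\g\in\G_0\g_0,\ \ell_0(\g)\le\log T}\psi(\g)=\sum_{s_j>\sigma}c_jT^{s_j}+O(T^\sigma).$$
The implied constant and $\sum|c_j|$ are bounded in terms of $\G,o,\mathcal F,\sigma$ alone, and
$$c_0=\frac{\nu_o(\psi_1e^{-\delta f_1})\,\nu_o(\psi_2e^{-\delta f_2})}{\delta\,[\G:\G_0]\,|\BMS|}.$$
\end{thm}

\begin{cor}\label{ball}
For $n=2,3$ one has $\theta=\max\{\frac{n-1}2,\frac{\delta(\delta+1)}{\delta+2}\}$. In particular,
$$\#\{\g\in\G:|\g|\le\log T\}=\sum_jc_jT^{s_j}+O(T^{(n-1)/2+\e})$$
for every $\e>0$ if $n=2$ and $\delta\le(\sqrt{17}-1)/4=0.780\ldots$, or if $n=3$ and $\delta\le\sqrt2$. The same holds for every $n$ if $\delta\le\frac{n-1}2+\frac1{10}$ and no cusp has rank greater than $\delta$.
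\end{cor}

For balls, Lax and Phillips \cite{LP} obtained $\eta=2\alpha/(n+1)$, up to a power of $\log T$. We know of no improvement in the literature for groups of infinite covolume. The value in Definition \ref{exp}(1) agrees with theirs for lattices and is larger for all other $\G$. For $n=2$, the exponent $\frac12+\e$ is the one conjectured for lattices in the hyperbolic circle problem; see \cite{CD} for recent work on cocompact groups. Bisectors were counted in \cite{BKS} for $n=2$, in \cite{Vi} for $n=3$, and in \cite{MO}, with smaller or unspecified savings.

\subsection{Counting in $H\ba G$}
Let $H$ be symmetric, or the expanding horospherical subgroup $N$, or $MN$. Assume that $[e]\G$ is discrete, in the sense that it has finitely many points in each compact set. For $H$ symmetric, choose $K$ and $\{a_t\}$ so that $Ho$ is totally geodesic and $X_0$ is normal to it. Let $p$ be the parabolic corank of \cite{OS}, that is, the maximum of $\operatorname{rank}\G_\xi-\operatorname{rank}(\G_\xi\cap H)$ over parabolic fixed points $\xi\in\partial(Ho)$. Put $p=0$ if there is no such point or if $H$ is not symmetric. By \cite[Theorem 1.14]{OS}, $|\PS|<\infty$ if and only if $p<\delta$.

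For $x=[e]a_tk$ with $t>0$ put $\xi_x=k^{-1}X_0^-$, where $X_0^-$ is the backward endpoint of $X_0$. Given $f\in C^\infty(\bS,\br)$, let
$$\mathcal B_T=\{x=[e]a_tk:\ 0<t\le\log T-f(\xi_x)\}.$$

\begin{thm}\label{B}
Let $f,\psi\in C^\infty(\bS,\br)$ and $\max\{\theta,p\}<\sigma<\delta$. For every $\G_0<\G$ of finite index containing $\G\cap H$ and every $\g_0\in\G$,
$$\sum_{x\in[e]\G_0\g_0\cap\mathcal B_T}\psi(\xi_x)=\frac{|\PS|\,\nu_o(\psi e^{-\delta f})}{\delta\,[\G:\G_0]\,|\BMS|}\,T^\delta+\sum_{\sigma<s_j<\delta}c_jT^{s_j}+O(T^\sigma).$$
The implied constant and $\sum|c_j|$ are bounded independently of $\G_0$ and $\g_0$.
\end{thm}

For these families, \eqref{mo} therefore holds with any $\eta_0<1-\max\{\theta,p,s_1\}/\delta$, where $s_1$ is omitted if it does not exist. This is optimal when $s_1>\max\{\theta,p\}$ and $c_1\ne0$.

\begin{cor}\label{quad}
Let $w_0\in\br^{n,1}$ be a non-zero vector with $w_0\G$ discrete, and let $\|\cdot\|$ be a norm which is smooth away from $0$. If $n=2$, assume that the skinning measure of the stabilizer of $w_0$ is finite. Then for $\theta<\sigma<\delta$,
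$$\#\{w\in w_0\G:\|w\|<T\}=\sum_{s_j>\sigma}c_jT^{s_j}+O(T^\sigma).$$
\end{cor}

For comparison, Kontorovich \cite{Ko} and Kontorovich and Lutsko \cite{KL} obtained $\eta=\alpha/2$ for $n=2$ and $H$ horospherical. The saving in \cite{KL} for sphere packings is at most $2\alpha/(n+2)$.

\begin{rmk}
One would like $\theta=\max\{\frac{n-1}2,\frac{\delta(\delta+1)}{\delta+2}\}$ for all $\G$. For $n\ge4$ we prove this only near the two ends of the range of $\delta$. Unlike \eqref{mo}, our theorems also require smooth $M$-invariant angular data.
\end{rmk}

\subsection{On the proofs}
We write the exponential sum over $\G$ at a large frequency as the pairing of two waves on $\G_0\ba\bH^n$. The weights $\psi_i$ may be cut down to a thin neighborhood of the limit set without changing the sum, and this makes the waves small in $L^2$. Localization near the limit set, and averaging over the frequency, are familiar from work on fractal Weyl bounds (\cite{Dy}, \cite{So}). The $L^2$-norm is governed by the way bisectors of pairs of orbit points meet the limit set. We estimate this by a bootstrap in case (2), and by an argument from the Falconer distance problem (\cite{Ma}, \cite{Li}) in case (3).

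Section \ref{prel} collects geometric facts. Sections \ref{low} and \ref{high} treat low and high frequencies, and Section \ref{bis} contains the bisector estimates. The theorems are proved in Sections \ref{pfA} and \ref{pfB}.

\section{The convex hull and normal coordinates}\label{prel}
Put $d=n-1$, $\rho=d/2$, $\beta=d-\delta$ and $|x|=\dist(o,x)$. Constants never depend on $\G_0$, on $\g_0$, or on the choice of functions in $\mathcal F$. Give $\bS$ the visual metric from $o$. Let $\Lambda$ be the limit set and $\Lambda(t)$ its closed $e^{-t}$-neighborhood. An element $g$ maps the complement of a ball of fixed radius about $g^-$ to within $O(e^{-|g|})$ of $g^+$. Since $\Lambda$ has at least two points, it follows that $\g^\pm\in\Lambda(|\g|-C)$ for $\g\in\G$.

\subsection{Volume near the convex hull}
Let $\mathcal C$ be a neighborhood of fixed radius of the convex hull of $\Lambda$. Choose it to contain $B(o,1)$ and, for every $t\ge0$, all points of $B(o,t+1)$ whose direction lies in $\Lambda(t)$. Geometric finiteness implies that $\G\ba\mathcal C$ has finite volume \cite{Bo}. Put $v_u(x)=\operatorname{vol}(\mathcal C\cap B(x,u))$, a function on $\G\ba\bH^n$, and $\mu=\max\{\delta,2d/3\}$.

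\begin{lem}\label{vol}
For $u\ge1$ we have $\|v_u\|_2\ll e^{\delta u}$ and $\|v_u\|_3\ll ue^{\mu u}$. Moreover, $\#\{\g:|\g|\le u\}\ll e^{\delta u}$, and $\Lambda(u)$ has measure $O(e^{-\beta u})$.
\end{lem}
\begin{proof}
Let $K_u$ be integration over balls of radius $u$, so that $v_u=K_u1_{\mathcal C}$. Let $\Pi$ be the finite rank projection onto the spectrum below $\rho^2$. By the standard bounds for spherical functions, $K_u$ acts on the $s_j$-eigenspace by a scalar $\asymp e^{s_ju}$, and $\|K_u(1-\Pi)\|\ll ue^{\rho u}$. This gives the first bound. The last two follow from $v_u(o)\ll\|v_{u+1}\|_2$.

By density, $\Pi$ maps $L^2\cap L^\infty$ onto its range. So for each integer $1\le k\le u$ there is $g$ with $\|g\|_2+\|g\|_\infty\ll e^{\delta(u-k)}$ and $\Pi K_kg=\Pi v_u$. Then
$$\|K_kg\|_\infty\le Z_k:=Ce^{\delta(u-k)+dk},\qquad\|v_u-K_kg\|_2\ll ue^{\delta(u-k)+\rho k}.$$
Hence $\int_{v_u>2Z_k}v_u^2\ll u^2e^{2\delta(u-k)+dk}$. As $v_u\ll e^{du}$, we obtain
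$$\int v_u^3\ll Z_1\|v_u\|_2^2+\sum_{k\le u}u^2e^{3\delta(u-k)+2dk}\ll u^3e^{3\mu u}.\qedhere$$
\end{proof}

\subsection{Normal coordinates}
The following construction is Epstein's \cite{Ep}. Use the hyperboloid model with $o=(0,\dots,0,1)$. For $f\in\mathcal F$ let $\mathbf n(\xi)=e^{-f(\xi)}(\xi,1)$. Let $\mathbf n^*(\xi)$ be the null vector orthogonal to the derivatives of $\mathbf n$ with $\langle\mathbf n,\mathbf n^*\rangle=-2$, and put
$$x(\tau,\xi)=\tfrac12\big(e^\tau\mathbf n(\xi)+e^{-\tau}\mathbf n^*(\xi)\big).$$
The curves $\tau\mapsto x(\tau,\xi)$ are unit speed geodesics, orthogonal to the level sets of $\tau$. We call them the \emph{normals} of $f$. At $\tau=0$ they are within bounded distance of $o$. So the backward endpoint $\xi^*$ of the normal ending at $\xi$ stays a definite distance from $\xi$.

In the Klein model, $(q,\xi)\mapsto[\mathbf n+q\mathbf n^*]$ is a diffeomorphism from $[0,q_0]\times\bS$ onto a collar of the boundary. Thus $\tau$ and $\xi$ are functions of $x$ outside a fixed ball, and
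\begin{equation}\label{tau}
\tau=|x|+f(\xi)+O(e^{-2\tau}),\qquad\nabla\tau=\nabla|x|+O(e^{-\tau}).
\end{equation}
Both $\xi$ and $e^\tau/\cosh|x|$ are smooth on the closed collar. Let $z=(z',z_n)$ be a half-space chart in which $o$ is at bounded distance from $(0,1)$. The Klein coordinates and $z_n\cosh|x|$ are smooth in $(z',z_n^2)$. Hence near $z=0$, with uniform bounds,
\begin{equation}\label{even}
\tau+\log z_n\ \text{ and }\ \xi\ \text{ are smooth functions of }(z',z_n^2).
\end{equation}

For $\g\in\G$ put $m_\g=|\g|/2$ and $\Psi_\g=\tau\circ\g-\tau$. By \eqref{even}, $\Psi_\g$ extends smoothly to $\bS$. For $f=0$ its zero set is the bisector of $o$ and $\g^{-1}o$. The \emph{$\g$-chart} is a half-space chart in which $o=(0,e^{m_\g})$ and $\g^{-1}o=(0,e^{-m_\g})$. Fix a large $m_0$ and let $\G^*=\{\g\in\G:m_\g\ge m_0\}$.

\begin{lem}\label{psi}
For $\g\in\G^*$, the set $\{|\Psi_\g|\le10\}$ lies in a region $\|z\|\asymp1$ of the $\g$-chart. On this region
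$$\Psi_\g=2\log\|z\|+c_\g+e^{-m_\g}F_\g(z',z_n^2),$$
where $c_\g$ and all derivatives of $F_\g$ are bounded. If $\tau(x)-m_\g$ is large, then $\Psi_\g(x)=\Psi_\g(\xi(x))+O(e^{2(m_\g-\tau(x))})$ there.
\end{lem}
\begin{proof}
Write $m=m_\g$. The first claim follows from \eqref{tau} and
$$\frac{\cosh|\g x|}{\cosh|x|}=\frac{e^{2m}\|z\|^2+1}{\|z\|^2+e^{2m}}.$$
For the second, apply \eqref{even} to $\tau$ in the chart $e^{-m}z$ and to $\tau\circ\g$ in the chart $e^{-m}z/\|z\|^2$. The third follows because $\xi(x)=z'+O(z_n^2)$ and $z_n\asymp e^{m-\tau}$.
\end{proof}

\section{Low frequencies by spectral methods}\label{low}
Keep the notation of Theorem \ref{A}, and let $\ell(\g)=\ell_0(\g)+O(e^{-|\g|})$ be real.

\begin{prop}\label{smooth}
Let $\max\{\rho,\delta-1\}<\sigma<\delta$. There are $N=N(\sigma)$ and numbers $c_j$ with $\sum|c_j|\ll1$ such that, for $\varphi\in C_c^\infty(-1,1)$ and $L\ge0$,
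$$\sum_{\g\in\G_0\g_0}\psi(\g)\,(1_{[0,\infty)}*\varphi)(L-\ell(\g))=\sum_{s_j>\sigma}c_j\tilde\varphi(s_j)e^{s_jL}+O(\|\varphi\|_{C^N}e^{\sigma L}),$$
where $\tilde\varphi(s)=\int\varphi(u)e^{-su}du$.
\end{prop}
\begin{proof}
Fix $\max\{\rho,\delta-1\}<\sigma_0<\sigma_1<\sigma$ and work in the strip $\sigma_0\le\Re s\le2d+1$. We use the usual formal eigenfunctions, as in \cite{GZ}. In polar coordinates $(r,\xi)$ about $o$,
$$(\Delta-s(d-s))\big(e^{-(s+2k)r}b(\xi)\big)=e^{-(s+2k)r}\big(-2k(2s+2k-d)b+\cdots\big),$$
where the dots stand for a series in positive powers of $e^{-2r}$. Start from $b_{i,0}=\psi_ie^{-sf_i}$ and solve recursively for $b_{i,k}$. With a cutoff $\chi$ vanishing near $r=0$ and a large fixed $k_0$, we obtain
$$U_i=\chi(r)\sum_{k<k_0}e^{-(s+2k)r}b_{i,k},\qquad F_i:=(\Delta-s(d-s))U_i\ll|s|^Ne^{-2k_0r},$$
both holomorphic in $s$.

Since $U_2\in L^2(\bH^n)$, it is the integral of $F_2$ against the Green function. The latter is asymptotic to $C(s)e^{-s\dist(x,y)}$, where $C(s)=\Gamma(s)/(2\pi^\rho\Gamma(s-\rho+1))$. Letting $x\to\xi$ gives
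$$b_{2,0}(\xi)=C(s)\int F_2(y)P(y,\xi)^s\,dy,\qquad P(y,\xi):=\lim_{x\to\xi}e^{|x|-\dist(x,y)}.$$
For all $y$ and $\g$ we also have, with $C'$ depending only on $d$,
$$U_1(\g y)=e^{-s|\g|}\Big(b_{1,0}(\g^+)P(y,\g^-)^s+O(|s|^Ne^{C'|y|-|\g|})\Big).$$
Indeed, this is trivial unless $|\g|-|y|$ is large. In that case $\g y$ has direction $\g^++O(e^{|y|-|\g|})$, and $|\g y|=|\g|-\log P(y,\g^-)+O(e^{|y|-|\g|})$. Therefore
$$C(s)\int U_1(\g y)F_2(y)\,dy=\psi(\g)e^{-s\ell(\g)}+O(|s|^Ne^{-(\Re s+1)|\g|}).$$

Let $\sharp$ denote summation over $\G_0$-translates. If $|F|\le1_{B(x,1)}$, then $\|F^\sharp\|_2\ll e^{d|x|}$ by Lemma \ref{vol}. So $F_1^\sharp$ and $(F_2\circ\g_0^{-1})^\sharp$ have $L^2$-norm $O(|s|^N)$, and $U_1^\sharp\in L^2$ for $\Re s>2d$. Summing over $\g$ gives
$$Z(s):=\sum_{\g\in\G_0\g_0}\psi(\g)e^{-s\ell(\g)}=C(s)\int_{\G_0\ba\bH^n}\big((\Delta-s(d-s))^{-1}F_1^\sharp\big)(F_2\circ\g_0^{-1})^\sharp+Z_1(s),$$
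where $Z_1$ is holomorphic and $O(|s|^N)$ in the whole strip.

The sum in the proposition is $\frac1{2\pi i}\int Z(s)\tilde\varphi(s)e^{sL}\,ds/s$ over $\Re s=2d+1$. For the part of the resolvent on the eigenspaces with $s_j>\sigma_1$, move the contour to $\Re s=\sigma_0$. For the rest, move it to $\Re s=\sigma$. Each part is uniformly bounded on its line by the spectral theorem. The poles give $c_j=s_j^{-1}\operatorname{Res}_{s_j}Z$. Express $F_i(s_j)$ by Cauchy's formula on a fixed contour around $[\sigma_1,d]$. Bessel's inequality then gives $\sum_{s_j>\sigma_1}|c_j|\ll1$, and the terms with $s_j\le\sigma$ go into the error.
\end{proof}

\section{High frequencies via a pairing of waves}\label{high}
Fix a small $\e>0$. Let $t$ be large and $R=e^r$ with $r\asymp_\e t$, and put $r_-=(1-\e)r$. A quantity is \emph{negligible} if it is $O(e^{-Nt})$ for every $N$. Write $\E_R$ for the average over $R\le|\la|\le2R$.

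\subsection{The mean square of a wave}
A function $a$ on $\bS$ has \emph{depth} $t_0\ge0$ if $\|a\|_{C^j}\ll_je^{jt_0}$ for all $j\ge0$. Choose a cutoff $0\le\Theta_{t_0}\le1$ of depth $t_0$, supported in $\Lambda(t_0)$ and equal to $1$ on $\Lambda(t_0+1)$. For a fixed $w\in C_c^\infty(-1,1)$ define
$$u[a]=e^{-\rho t}\big(w(\tau-t)\,a(\xi)\,e^{-i\la\tau}\big)^\sharp\in L^2(\G_0\ba\bH^n).$$
Unfolding gives
\begin{equation}\label{unf}
\langle u[a],u[b]\rangle=\sum_{\g\in\G_0}e^{-dt}\int w(\tau-t)\,\overline{w(\tau\circ\g-t)}\,a(\xi)\,\overline{b(\xi\circ\g)}\,e^{i\la\Psi_\g}\,dx.
\end{equation}
For a function $0\le A\le1$ on $\bS$, or a subset viewed as its indicator, put
$$V(A;m,h)=\int_\bS A+\sum_{\g\in\G^*,\ m_\g\le m}\ \int_{\{\xi\in\bS:\,|\Psi_\g(\xi)|\le h\}}A.$$
Finally, set
$$\fm(t_0,r)=\sup_{f\in\mathcal F}V(\Lambda(t_0);\,t_0-r,\,e^{-r}).$$
These two quantities are defined with $\G$, not $\G_0$.

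\begin{lem}\label{ms}
Let $a,b$ have depth $t_0\le t+(\frac12-\e)r$. They may depend on $\la$, for $R/2\le|\la|\le4R$.
\begin{enumerate}
\item The terms of \eqref{unf} with $\g\in\G^*$ and $m_\g>t_0-r_-$ have negligible sum.
\item If $|(\la\partial_\la)^ja|\ll_jA$ for all $j\ge0$, then $\E_R\|u[a]\|^2\ll V(A;t_0-r_-,e^{-r_-})$, up to a negligible term.
\end{enumerate}
\end{lem}
\begin{proof}
There are $e^{O(t)}$ non-zero terms. In the $\g$-chart, the vector field $Y=z\cdot\partial_z$ preserves hyperbolic volume. By Lemma \ref{psi} and its proof, $Y\Psi_\g\asymp1$, and $Y^j\tau$ and $Y^j(\tau\circ\g)$ are bounded for $j\ge1$. Each $Y$-derivative of $a(\xi)$ or $b(\xi\circ\g)$ costs $O(1+e^{t_0-m_\g})$. So each integration by parts along $Y$ gains $e^{-\e r}$, which proves (1).

For (2), majorize $\E_R$ by a smooth average. The finitely many $\g\notin\G^*$ contribute $O(\int A)$. In the other terms, integration by parts in $\la$ restricts $x$ to $|\Psi_\g(x)|\le R^{-1+\e/2}$, up to a negligible error. By (1) we may assume $m_\g\le t_0-r_-$, and then $2(m_\g-t)\le-r$. Lemma \ref{psi} now gives $|\Psi_\g(\xi(x))|\le e^{-r_-}$. Finally, $e^{-dt}dx\asymp d\tau\,d\xi$.
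\end{proof}

\subsection{The exponential sum}
Given $\g$, let $(\tau_1,\xi_1)$ be the coordinates of $f_1$, and let $(\tau_2,\xi_2)$ be those of $f_2$ composed with $\g^{-1}$.

\begin{lem}\label{perp}
If $|\g|$ is large, there is a normal of $f_1$ whose reverse is the $\g$-image of a normal of $f_2$. Along it, $\xi_1=\g^++O(e^{-|\g|})$, $\xi_2=\g^-+O(e^{-|\g|})$, and $\tau_1+\tau_2$ is a constant $\ell(\g)=\ell_0(\g)+O(e^{-|\g|})$.
\end{lem}
\begin{proof}
Consider $\xi\mapsto\g((\g^{-1}\xi^*)^*)$, where the inner star refers to $f_1$ and the outer one to $f_2$. For $\xi$ in a small fixed ball about $\g^+$, the point $\g^{-1}\xi^*$ is within $O(e^{-|\g|})$ of $\g^-$. So the image of $\xi$ is within $O(e^{-|\g|})$ of $\g^+$. Brouwer's theorem gives a fixed point, hence the normal. At the point $x$ of this normal where $\tau_1=\tau_2$, the directions to $o$ and $\g o$ make an angle $\pi-O(e^{-|\g|/2})$. Thus $|x|+|\g^{-1}x|=|\g|+O(e^{-|\g|})$, and \eqref{tau} gives the value of $\ell$.
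\end{proof}

Put $\ell=\ell_0$ on the remaining elements. Fix $W=w_1*w_2$ equal to $1$ near $0$, with $w_i\in C_c^\infty(-1,1)$. For $L=\log T=2t$ let
$$S(\la)=\sum_{\g\in\G_0\g_0}\psi(\g)\,W(\ell(\g)-L)\,e^{-i\la\ell(\g)}.$$

\begin{prop}\label{pair}
If $T^\e\le R\le T^{1-\e}$ and $0\le t_0\le t+(\frac12-\e)r$, then
$$\E_R|S|\ll(RT)^\rho\,\fm(t_0,r_-)+T^{\delta-1}.$$
\end{prop}
\begin{proof}
Let $a_i=\psi_i\Theta_{t_0}$ and
$$J_\g=\int w_1(\tau_1-t)\,w_2(\tau_2-t)\,a_1(\xi_1)\,a_2(\xi_2)\,e^{-i\la(\tau_1+\tau_2)}\,dx.$$
Then
\begin{equation}\label{fold}
\sum_{\g\in\G_0\g_0}J_\g=T^\rho\int_{\G_0\ba\bH^n}u[a_1]\cdot(u[a_2]\circ\g_0^{-1}),
\end{equation}
where $u[a_2]$ is formed with $\g_0^{-1}\G_0\g_0$. The $j$-th covariant derivatives of the amplitude are $O(\varrho^{-j})$, where $\varrho=R^{-1/2+\e}$. If $|\g|>L+C$, then $J_\g=0$. If $|\g|<L-C$, then $|\nabla(\tau_1+\tau_2)|\gg1$ on the support by \eqref{tau}, so $J_\g$ is negligible. For large $C$, neither kind of element occurs in $S$.

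Let $|\g|=L+O(1)$. Choose a half-space chart in which the normal of Lemma \ref{perp} is the upward vertical axis and $\tau_1=\tau_2$ at $(0,1)$. Write $z=e^v(y,1)$, so that $dx=dv\,dy$. The support lies in a fixed compact set. Put $\Phi=\log(1+\|y\|^2)$. Applying \eqref{even} in the charts $e^{-\ell/2}z/\|z\|^2$ and $e^{-\ell/2}z$ gives
$$\tau_1=\tfrac\ell2+v+\Phi+T^{-1}E_1,\qquad\tau_2=\tfrac\ell2-v+T^{-1}E_2,$$
$$\psi_1(\xi_1)\psi_2(\xi_2)=\psi(\g)+T^{-1/2}E_3+T^{-1}E_4.$$
All $E_i$ are bounded in $C^\infty$, and $E_3$ is odd in $y$. Since the axis is a gradient line of both $\tau_i$, the functions $E_1,E_2$ and their gradients vanish on $y=0$.

The values of $\xi_i$ on the axis are within $O(1/T)$ of $\Lambda$. So both cutoffs $\Theta_{t_0}(\xi_i)$ equal $1$ for $\|y\|\le c\varrho$. Elsewhere the $y$-gradient of $\tau_1+\tau_2$ is $\gg\varrho$. Since $R\varrho^2=R^{2\e}$, integration by parts removes the cutoffs at negligible cost.

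By stationary phase, $\int Be^{-i\la\Phi}dy\ll R^{-\rho}$ for $B$ bounded in $C_c^\infty$, and the bound improves to $R^{-\rho-1}$ if $B(0)=0$. The improved bound applies to $(T/\la)(e^{-i\la(E_1+E_2)/T}-1)$, and the odd term integrates to zero. Hence
$$J_\g=e^{-i\la\ell}\Big(\psi(\g)\int(w_1*w_2)(\ell-L+\Phi)\,e^{-i\la\Phi}\,dy+O(R^{-\rho}T^{-1})\Big).$$
The last integral has the asymptotic expansion
$$c_\pm|\la|^{-\rho}\Big(1+\sum_{k\ge1}\la^{-k}P_k\Big)(w_1*w_2)(\ell-L).$$
Here $c_\pm\ne0$ depends on the sign of $\la$, and the $P_k$ are differential operators with constant coefficients. Inverting this series, replace $w_1$ by a finite sum $\sum_k\la^{-k}w_{1,k}$ for which the integral is $c_\pm|\la|^{-\rho}(W(\ell-L)+O(T^{-1}))$. Then $S=c_\pm^{-1}|\la|^\rho\sum J_\g+O(T^{\delta-1})$. For each $w_{1,k}$, apply \eqref{fold}, the Cauchy--Schwarz inequality and Lemma \ref{ms}(2).
\end{proof}

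\section{Bisectors and the limit set}\label{bis}
Let $P(\kappa)$ be the following statement: for every $\e>0$,
$$\fm(t_0,r)\ll_\e e^{-\beta t_0+\e r}\qquad\text{whenever }0\le t_0\le\kappa r.$$
For $t_0\le r$ the sum in $V$ is empty, so $P(1)$ holds by Lemma \ref{vol}.

\subsection{The case $\delta>n-2$}
Suppose that $0<\beta<1$. Put
$$\kappa^*=\begin{cases}\min\{1/\beta,\,1+1/\delta\}&\text{if }\delta\ge2d/3,\\ \min\{1/\beta,\,2\}&\text{otherwise},\end{cases}\qquad\omega=\kappa^*-1\in(0,\tfrac32].$$

\begin{prop}\label{boot}
$P(\kappa)$ holds for every $\kappa<\kappa^*$.
\end{prop}

The main step is a converse to Lemma \ref{ms}, which bounds $V$ by norms of waves.

\begin{lem}\label{conv}
Suppose that $P(\kappa)$ holds, where $1\le\kappa<\kappa^*$. Then for all $C,\e>0$,
$$V(\Lambda(\kappa^*r-C);\,\omega r,\,e^{-r})\ll e^{-\beta\kappa r+\e r}.$$
\end{lem}
\begin{proof}
Put $q=1-\beta\kappa>0$ and
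$$y(\e)=\limsup_{r\to\infty}\frac1r\log\ \sup_{f\in\mathcal F,\ e^{-r}\le h\le1}h^{-1}V\big(\Lambda((\kappa^*-\e)r);\,(\omega+\e)r,\,h\big).$$
This is finite and non-decreasing in $\e$. We show that for small $\e$,
\begin{equation}\label{rec}
y(\e)\le\max\{q,\tfrac12(q+y(2\e))\}+O(\e).
\end{equation}
Letting $\e\to0$ gives $y(0+)\le q$, which implies the lemma. Write $t_1=(\kappa^*-\e)r$, $E=\Lambda(t_1)$, $m=(\omega+\e)r$ and $m'=m+\e r$.

\emph{Step 1: a bound for $V_0:=V(E;m',3)$.} Let $\g\in\G^*$ and $j-1<m_\g\le j$, and let $x_\g$ be the midpoint of $[o,\g^{-1}o]$. By Lemma \ref{psi}, rays from $o$ to $\{|\Psi_\g|\le3\}$ pass within bounded distance of $x_\g$. Consider their points at distance between $t_1$ and $t_1+1$ from $o$. We find that $E\cap\{|\Psi_\g|\le3\}$ has measure
$$\ll e^{-dt_1}v_{t_1-j+C}(x_\g)\ll e^{-dt_1}\int_{B(o,j+1)\cap B(\g^{-1}o,j+1)}v_{t_1-j+C+1}.$$
The ball $B(x,j+1)$ contains $O(v_{j+2}(x))$ orbit points. So the sum over these $\g$ is $\ll e^{-dt_1}\int_{\G\ba\bH^n}v_{j+2}^2\,v_{t_1-j+C+1}$. H\"older's inequality and Lemma \ref{vol} give
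$$V_0\ll\exp\big((\mu(2\omega+1)-d(\omega+1)+O(\e))r\big).$$
The number $\mu(2\omega+1)-d(\omega+1)$ equals $\delta\omega-\beta\kappa^*\le q$ if $\delta\ge2d/3$, and $d(\omega-1)/3\le0$ otherwise. Hence $V_0\ll e^{(q+O(\e))r}$.

\emph{Step 2: a positive measure.} We use the waves of Section \ref{high} with $\G_0=\G$, $t=10r$, and $w\ge0$ equal to $1$ on $[-\frac12,\frac12]$. Since $\beta>0$, the set $\Lambda$ is null, so we may work in one stereographic chart of $\bS$ containing it. Define $G_\g\ge0$ by
$$G_\g\,d\tau\,d\xi=e^{-dt}w(\tau-t)\,w(\tau\circ\g-t)\,dx.$$
Let $\phi\ge0$ be a smooth even function on $\br^d$ with $\int\phi=1$ and $\hat\phi\ge0$, supported in a small fixed ball. Define a positive measure on $\br$ by
$$\fp=\sum_{m_\g\le m'}(\Psi_\g)_*\Big(1_E(\xi)\,G_\g\,\hat\phi(e^{-m}\nabla_\xi\Psi_\g)\,d\tau\,d\xi\Big).$$
Its mass is $O(V_0)$. By Lemma \ref{psi}, the $j$-th $\xi$-derivatives of $\Psi_\g$ and $G_\g$ are $O(e^{jm_\g})$ where $|\Psi_\g|\le10$. This also holds for the finitely many $\g\notin\G^*$. If the support of $\phi$ is small enough, the factor $\hat\phi$ is therefore at least $\frac12$ when $m_\g\le m$. So for $e^{-r}\le h\le\frac18$, Fej\'er's kernel gives
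\begin{equation}\label{ess}
h^{-1}V(E;m,h)\ll h^{-1}\fp([-2h,2h])\ll\int_{|\la|\le e^r}|\hat\fp(\la)|\,d\la,
\end{equation}
where $\hat\fp(\la)=\int e^{i\la u}d\fp(u)$. For $\frac18<h\le1$ the left side is $O(V_0)$. The range $|\la|\le e^{3\e r}$ contributes $O(e^{3\e r}V_0)$ to the integral.

\emph{Step 3: $\hat\fp$ as an inner product.} Let $|\la|\asymp R$ with $e^{3\e r}\le R\le e^r$. Put
$$a(\xi)=\int1_E(\xi-e^{-m}\zeta/|\la|)\,\phi(\zeta)\,d\zeta,\qquad b=\Theta_{\kappa(1-\e)\log R}.$$
Both have depth $m+\log R$. By Lemma \ref{ms}(1), only terms with $m_\g\le m'$ matter in $\langle u[a],u[b]\rangle$.

On the support of such a term, $\xi(x)$ is within $e^{-t_1}+O(e^{-m}/R)$ of $\Lambda$. This distance is both $o(e^{-m_\g})$ and $O(R^{\e-\kappa^*})$. In the ball model, $\g$ is uniformly Lipschitz on the region of Lemma \ref{psi}, and it preserves $\Lambda$. Hence $\xi(\g x)$ is within $O(R^{\e-\kappa^*})$ of $\Lambda$. For $\e<\kappa^*-\kappa$ and $r$ large, it follows that $b(\xi(\g x))=1$.

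Up to a negligible error, therefore,
$$\langle u[a],u[b]\rangle=\sum_{m_\g\le m'}\iiint1_E(\xi)\,\phi(\zeta)\,(G_\g e^{i\la\Psi_\g})(\tau,\xi+e^{-m}\zeta/|\la|)\,d\zeta\,d\tau\,d\xi.$$
Expand $G_\g$ to order zero and $\Psi_\g$ to order one in $\zeta$. The remainder in the integrand is $O(e^{2\e r}/R)$, and it vanishes unless $|\Psi_\g(\xi)|\le3$. Thus
\begin{equation}\label{inner}
\hat\fp(\la)=\langle u[a],u[b]\rangle+O(e^{2\e r}V_0/R).
\end{equation}

\emph{Step 4: the two norms.} Lemma \ref{ms}(2) and $P(\kappa)$ give
$$R\,\E_R\|u[b]\|^2\ll e^{(q+O(\e))r}.$$
For $a$, apply Lemma \ref{ms}(2) with $A$ the average of $1_E$ over balls of radius $e^{-m}/R$. Moving $\xi$ by this amount changes $\Psi_\g$ by $O(e^{\e r}/R)$ when $m_\g\le m'$. So by Fubini's theorem,
$$R\,\E_R\|u[a]\|^2\ll R\,V(E;m',Ce^{\e r}/R)\ll e^{(y(2\e)+2\e)r}.$$
Insert \eqref{inner} in \eqref{ess} and apply the Cauchy--Schwarz inequality on each dyadic range. This proves \eqref{rec}.
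\end{proof}

\begin{proof}[Proof of Proposition \ref{boot}]
Assume $P(\kappa)$, let $\kappa\le\kappa'<\kappa^*$, and let $r<t_0\le\kappa'r$ with $r$ large. Consider the $\g\in\G^*$ with $j-1<m_\g\le j$, where $j\le t_0-r+1$. Put $r_j=j/\omega$. Then $r_j\le r$ and $\kappa^*r_j=j+r_j\le t_0+1$.

In the $\g$-chart, $\Psi_\g$ has derivative $\asymp1$ along boundary rays from the origin. Suppose that such a ray meets $\Lambda(t_0)\cap\{|\Psi_\g|\le e^{-r}\}$. The intersection has length $O(e^{-r})$. The part of the ray where $|\Psi_\g|\le e^{-r_j}$ has length $\asymp e^{-r_j}$, and it lies in $\Lambda(\kappa^*r_j-C)$. Integrating over rays and using Lemma \ref{conv}, these $\g$ contribute to $\fm(t_0,r)$ at most a constant times
$$e^{r_j-r}\,V(\Lambda(\kappa^*r_j-C);\,\omega r_j,\,e^{-r_j})\ll e^{-r+(1-\beta\kappa+\e)r_j}.$$
Summing over $j$, we obtain $P(\kappa')$ provided that
$$(1-\beta\kappa)\,\frac{\kappa'-1}{\kappa^*-1}\le1-\beta\kappa'.$$
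This inequality is strict whenever $\kappa=\kappa'<\kappa^*$. By continuity, the supremum of the $\kappa$ for which $P(\kappa)$ holds cannot be smaller than $\kappa^*$.
\end{proof}

\subsection{The case of $\delta$ near $(n-1)/2$}
The next lemma combines Mattila's bound for spherical averages \cite{Ma} with Liu's $L^2$-identity \cite{Li}.

\begin{lem}\label{fal}
Let $d\ge2$, $\frac{d-1}2<s<\frac{d+1}2$ and $0<h<1$. Let $0\le g\ll h^{s-d}$ be supported in a fixed ball of $\br^d$, with $\int_{B(x,\varrho)}g\ll\varrho^s$ for all $x$ and $\varrho$. Let $g^*(x)$ be the supremum, over $\varrho\asymp1$, of the integral of $g$ over the $Ch$-neighborhood of the sphere $\partial B(x,\varrho)$. Then $\int g^*g\ll h^{(2s-d+1)/4}$.
\end{lem}
\begin{proof}
Let $A_\varrho g(x)$ be the mean of $g$ over $\partial B(x,\varrho)$. Use the Cauchy--Schwarz inequality, and then Plancherel's theorem for the radial function $y\mapsto A_{\|y\|}g(x)$:
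$$g^*(x)^2\ll h\int_0^\infty|A_\varrho g(x)|^2\varrho^{d-1}d\varrho=ch\int_0^\infty\Big|\int_{S^{d-1}}\hat g(\la\zeta)e^{i\la x\cdot\zeta}d\zeta\Big|^2\la^{d-1}d\la.$$
Let $\mathcal E$ be the operator $F\mapsto\int F(\zeta)e^{i\la x\cdot\zeta}d\zeta$ from $L^2(S^{d-1})$ to $L^2(g\,dx)$. The kernel of $\mathcal E\mathcal E^*$ is $O((\la\|x-y\|)^{-(d-1)/2})$. Schur's test gives $\|\mathcal E\|^2\ll\la^{-(d-1)/2}$. Therefore
$$\int(g^*)^2g\ll h\int\frac{|\hat g(\zeta)|^2}{\|\zeta\|^{(d-1)/2}}\,d\zeta=c'h\iint\frac{g(x)g(y)}{\|x-y\|^{(d+1)/2}}\,dx\,dy\ll h^{s-(d-1)/2}.$$
Since $\int g\ll1$, the claim follows.
\end{proof}

\begin{prop}\label{near}
Suppose that $d\ge2$, $\alpha<\frac12$, and no cusp has rank greater than $\delta$. Then $\fm(2r,r)\ll_\e e^{(-\rho-\frac14+\frac52\alpha+\e)r}$.
\end{prop}
\begin{proof}
The Assouad dimension of $\Lambda$ is the maximum of $\delta$ and the cusp ranks \cite{Fr}, so it equals $\delta$. This means that for any $s>\delta$, the part of $\Lambda$ in a ball of radius $\varrho$ is covered by $O((\varrho/\varrho')^s)$ balls of radius $\varrho'\le\varrho$. Take $s$ close to $\delta$.

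Consider the $\g\in\G^*$ with $j-1<m_\g\le j\le r+1$, and put $h=e^{-j}$. The points $\g^-$ lie in $\Lambda(2j-C)$. By discreteness, each ball of radius $h^2$ contains $O(1)$ of them. Cover them by $O(h^{-s})$ balls of radius $h$.

Fix one of these balls. Use the stereographic chart centered at its center, dilated by $1/h$. By Lemma \ref{psi}, the set $\{|\Psi_\g|\le e^{-r}\}$ is then within $O(h)$ of a sphere about $\g^-$ of radius $\asymp1$. Let $g$ be $h^{s-d}$ times the indicator of the $Ch$-neighborhood of $\Lambda$, restricted to a large fixed ball. It satisfies the hypotheses of Lemma \ref{fal}. Count the pairs consisting of an element $\g$ and a grid cube of side $h$ which meets $\Lambda(2r)\cap\{|\Psi_\g|\le e^{-r}\}$. Their number is
$$\ll h^{-2s}\int g^*g\ll h^{-2s+1/4+\alpha/2}.$$

In $\bS$, each cube has diameter $O(h^2)$, so it meets $\Lambda(2r)$ in measure $O(e^{-2dr}(h^2e^{2r})^s)$. Summing over the balls, these $\g$ contribute
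$$\ll e^{-2(d-s)r}\,e^{(s-1/4-\alpha/2)j}.$$
Sum over $j\le r+1$, and use $\beta=\rho-\alpha$ and $\delta=\rho+\alpha$. The measure of $\Lambda(2r)$ itself is smaller than the resulting bound.
\end{proof}

\section{Effective counting in bisectors}\label{pfA}
\begin{proof}[Proof of Theorem \ref{A}]
We first claim that
\begin{equation}\label{goal}
\E_R|S|\ll T^{\theta+O(\e)}\qquad\text{for }T^\e\le R\le T^{\eta+\e}.
\end{equation}
Note that $\eta<1$ and $\eta\le\alpha$. If $P(\kappa)$ holds, take $t_0=\min\{t+(\frac12-\e)r,\kappa r_-\}$ in Proposition \ref{pair}. This gives
$$\E_R|S|\ll T^{O(\e)}\big((RT)^{\delta/2}+T^\rho R^{\rho-\beta\kappa}\big)+T^{\delta-1}.$$
So \eqref{goal} holds as soon as
$$\eta\le\frac\delta{\delta+2}\qquad\text{and}\qquad\eta\,(1+\rho-\beta\kappa)\le\alpha+O(\e).$$

In case (1) of Definition \ref{exp}, take $\kappa=1$ and use $\alpha\le\delta/2$.

Case (2) coincides with case (1) if $\beta=0$. Otherwise take $\kappa=\kappa^*-\e$ and use Proposition \ref{boot}. The number $1+\rho-\beta\kappa^*$ equals $\rho$ if $\kappa^*=1/\beta$, and equals $\alpha(\delta+2)/\delta$ if $\kappa^*=1+1/\delta$. It is less than $1$ if $\kappa^*=2$ and $\delta<2d/3$. In each event the condition holds.

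Case (3) is contained in case (2) if $n=2$. For $n\ge3$, take $t_0=2r_-$, which is allowed because $r\le L/5$. Since $\frac52\alpha\le\frac14$, Propositions \ref{pair} and \ref{near} give $\E_R|S|\ll T^{\rho+O(\e)}$. This proves \eqref{goal}.

By linearity we may assume $\psi_i\ge0$. The theorem is trivial for bounded $T$, since the sum is empty for $T$ near $0$. Let $T$ be large, $h\asymp T^{-\eta}$ and $h'=T^{-2\e}$. Choose $\varphi,\varphi'\in C_c^\infty(-1,1)$ of integral $1$, where $\varphi\ge0$ and the moments of $\varphi'$ of orders $1,\dots,N'$ vanish. Here $N'$ is large in terms of $\e$. With $\varphi_h(u)=h^{-1}\varphi(u/h)$, put
$$Q=1_{[0,\infty)}*\varphi_h,\qquad Q'=Q*\varphi'_{h'},\qquad D=Q-Q'.$$

Fix $\sigma'\in(\theta,\sigma)$. The transform of $\varphi_h*\varphi'_{h'}$ at $s_j$ is $1+O(h)$. So Proposition \ref{smooth} gives
$$\sum\psi(\g)Q'(L-\ell(\g))=\sum_{s_j>\sigma'}c_jT^{s_j}+O(T^{\sigma'+O(\e)}).$$
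The function $D$ is supported in $[-2h',2h']$, where $W=1$. Therefore
$$\sum\psi(\g)D(L-\ell(\g))=\frac1{2\pi}\int\hat D(\la)\,e^{i\la L}S(\la)\,d\la.$$
Here
$$|\hat D(\la)|\ll|\la|^{-1}\min\{1,\ (h'|\la|)^{N'},\ (h|\la|)^{-N'}\}.$$
Outside $T^\e\le|\la|\le T^{\eta+\e}$, the bound $S\ll T^\delta$ gives a contribution $O(1)$. Inside, \eqref{goal} gives $O(T^{\theta+O(\e)})$. For small $\e$ we conclude that
$$\sum\psi(\g)Q(L-\ell(\g))=\sum_{s_j>\sigma}c_jT^{s_j}+O(T^\sigma).$$
Since $\ell-\ell_0=O(1/T)$ when $|\g|=L+O(1)$, the sharp count lies between the values of the left side at $L\pm2h$. This proves the expansion.

Finally, Roblin's theorem \cite[Th\'eor\`eme 4.1.1]{Ro}, applied to $\G_0$ and the points $o$ and $\g_0o$, shows that the sum of the Dirac masses at $(\g^+,\g^-)$ over $\g\in\G_0\g_0$ with $|\g|\le L$, multiplied by $\delta[\G:\G_0]|\BMS|e^{-\delta L}$, converges weakly to $\nu_o\otimes\nu_o$. This identifies $c_0$.
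\end{proof}

\begin{rmk}\label{rob}
Theorem \ref{A} remains true, with the same $c_j$, if $\ell_0(\g)$ and $\psi(\g)$ are changed by $O(e^{-|\g|})$. The change of weights costs $O((1+T^{\delta-1})\log T)$, and the change of lengths is absorbed by the comparison at $L\pm2h$.
\end{rmk}

Corollary \ref{ball} is the case $f_i=0$, $\psi_i=1$. Its two thresholds for $n=2,3$ are the solutions of $\alpha=\delta/(\delta+2)$.

\section{Effective uniform counting in $H\ba G$}\label{pfB}
Put $\G_H=\G\cap H$ and $t(g)=\dist(go,Ho)$. Let $\mathcal N=HX_0$, a set of unit normals to $Ho$. For $X\in\mathcal N$ let $c_X$ be the ray with initial vector $X$, and $X^+$ its endpoint. For $g=ha_tk$ with $t>0$ put $X_g=hX_0$, so that $c_{X_g}$ passes through $go$. We sort the rays by the first orbit point that they approach.

\begin{lem}\label{part}
There are elements $g_i\in\G$ and functions $\chi_i\in C_c^\infty(\mathcal N)$ such that, with $t_i=t(g_i)$:
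\begin{enumerate}
\item $\sum_i\sum_{h\in\G_H}\chi_i(hX)=1$ if $c_X$ meets $\G o$ or ends at a conical limit point;
\item if $\chi_i(X)\ne0$, then $c_X$ passes within bounded distance of $g_io$ and contains no orbit point $go$ with $t(g)<t_i$;
\item the functions $\psi^{(i)}:g_i^{-1}X^+\mapsto\chi_i(X)$, extended by zero, form a bounded subset of $C^\infty(\bS)$;
\item $\#\{i:t_i\le u\}\ll e^{pu}$.
\end{enumerate}
\end{lem}
\begin{proof}
List representatives $g_i$ of $\G_H\ba\G$ with $t_i$ non-decreasing. Fix a large $C$ and a smooth $b\ge0$, equal to $1$ on $[0,C+1]$ and to $0$ beyond $C+2$. Let $0\le\vartheta\le1$ be smooth, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. Put
$$b_g(X)=\int_0^\infty b(\dist(c_X(u),go))\,du,\qquad B_i=\sum_{h\in\G_H}b_{hg_i},$$
$$\chi_i=b_{g_i}\frac{\vartheta(B_i)}{B_i}\prod_{j<i}(1-\vartheta(B_j)).$$
Discard the indices with $\chi_i\equiv0$. The sum in (1) is $1-\prod_j(1-\vartheta(B_j))$, and $b_g(X)\ge1$ if $c_X$ meets $B(go,C)$. This gives (1) and (2), because a ray to a conical limit point returns to a fixed compact part of $\G\ba\bH^n$.

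For an $H$-invariant metric on $\mathcal N$, the support of $b_g$ has diameter $O(e^{-t(g)})$ and its $k$-th derivatives are $O(e^{kt(g)})$. On the support of $b_{g_i}$, the coordinate $g_i^{-1}X^+$ is a dilation by $e^{t_i}$, up to maps with bounded derivatives. In this coordinate, the derivatives of positive order of $b_g$ are $O(e^{t(g)-t_i})$ when $t(g)\le t_i$. For each $X$ and $u$, only $O(1)$ elements $g\in\G$ with $u\le t(g)\le u+1$ have $X\in\operatorname{supp}b_g$. Summing a geometric series gives (3).

For (4), let $t_i$ be large and let $I$ be the perpendicular from $Ho$ to $g_io$. Except for a final piece of bounded length, $I$ is within distance $1$ of a ray $c_X$ with $\chi_i(X)\ne0$, and so stays at distance at least $C-1$ from $\G o$. In the horospherical case, the feet of all perpendiculars to orbit points are within a fixed distance of $\G o$ \cite[\S4.4]{MO}. So for large $C$ only finitely many indices remain.

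Let $H$ be symmetric. We use the thick-thin decomposition \cite{Bo}, with a $\G$-invariant family of disjoint horoballs avoiding $o$. The path from $o$ to the foot of $I$ and then along $I$ turns at a right angle. So it stays within a fixed distance of $[o,g_io]$, and hence of the convex hull. For large $C$, the foot of $I$ therefore lies deep inside a horoball $\mathcal H$ of the family, and $g_io$ is at bounded distance from $\partial\mathcal H$.

The segment from $o$ to the foot crosses $\partial\mathcal H$ at a point of $Ho$ within a fixed distance of $\G o$. By discreteness, $\mathcal H$ belongs to a finite list modulo $\G_H$, independent of $C$. If the base point $\xi$ of $\mathcal H$ is not in $\partial(Ho)$, then $Ho\cap\mathcal H$ is bounded, which is impossible for large $C$. Thus $g_i\in\G_H\G_\xi F$, with $F$ finite and $\xi$ in a finite set of parabolic fixed points in $\partial(Ho)$.

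Put $\xi=\infty$. A subgroup $\G'$ of finite index in $\G_\xi$ acts on some affine subspace by translations $v_\g$. Let $\operatorname{pr}$ be the linear projection orthogonal to $\partial(Ho)$. Then $e^{t(\g g)}\asymp1+\|\operatorname{pr}v_\g\|$ for $\g\in\G'$ and $g\in F$. The homomorphism $\g\mapsto\operatorname{pr}v_\g$ vanishes on $\G'\cap H$, and it is proper on $\G'/(\G'\cap H)$ by discreteness. So its image is a lattice of rank at most $p$, and (4) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Lemma \ref{part}(1), the sum in the theorem is $\sum_iN_i$, where
$$N_i=\sum_{\g\in\G_0\g_0,\ [e]\g\in\mathcal B_T}\chi_i(X_\g)\,\psi(\xi_{[e]\g}).$$
Near the support of $\psi^{(i)}$ put
$$f^{(i)}(\zeta)=\lim_{x\to\zeta}\big(\dist(g_ix,Ho)-|x|\big)-t_i.$$
In the hyperboloid model, $\sinh\dist(x,Ho)$ is the norm of a linear function of $x$ if $H$ is symmetric. In the horospherical case the same is true of $e^{\dist(x,Ho)}$ outside the horoball. So $f^{(i)}(\zeta)=\log\|\pi_i(\zeta,1)\|$ for uniformly bounded linear maps $\pi_i$. By (2), $f^{(i)}$ is bounded on the support of $\psi^{(i)}$. It therefore extends from a fixed neighborhood of this support to a bounded family in $C^\infty(\bS)$.

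Write $\g=g_i\g'$. Suppose that $|\g'|$ is large and that $\chi_i(X_\g)$ or $\psi^{(i)}(\g'^+)$ is non-zero. By (2), the perpendicular from $Ho$ to $\g o$ passes within bounded distance of $g_io$. So, with errors $O(e^{-|\g'|})$ uniform in $i$,
$$\chi_i(X_\g)=\psi^{(i)}(\g'^+),\qquad\xi_{[e]\g}=\g'^-,\qquad t(\g)=t_i+|\g'|+f^{(i)}(\g'^+).$$
The element $\g'$ runs over a coset of $g_i^{-1}\G_0g_i$, which has the same spectrum as $\G_0$. Theorem \ref{A} and Remark \ref{rob} give
$$N_i=\sum_{s_j>\sigma}c_{ij}(Te^{-t_i})^{s_j}+O\big((Te^{-t_i})^\sigma\big),$$
uniformly in $i$. Since $\sigma>p$, Lemma \ref{part}(4) allows us to sum over $i$.

By conformality, $e^{-\delta t_i}\nu_o(\psi^{(i)}e^{-\delta f^{(i)}})$ is the integral of $\chi_i$ against the skinning measure. Conical limit points have full $\nu_o$-measure \cite{Su}, so by (1) these numbers add up to $|\PS|$. This gives the leading coefficient.
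\end{proof}

\begin{proof}[Proof of Corollary \ref{quad}]
The stabilizer of $w_0$ is conjugate to $K$, $\operatorname{SO}(n-1,1)^\circ$ or $MN$. Here $p=0$ except in the second case, where $\operatorname{pr}$ has rank one and so $p\le1$. Thus $p\le\theta$ if $n\ge3$. If $n=2$, the hypothesis forces $p=0$.

For $x=[e]a_tk$ we have $\log\|w_0a_tk\|=t+f(\xi_x)+O(e^{-2t})$ with $f$ smooth. So the count lies between the counts for $\mathcal B_{T-C}$ and $\mathcal B_{T+C}$, up to $O(1)$, and Theorem \ref{B} applies. In the second case we treat the two sides of the hyperplane $Ho$ separately.
\end{proof}

\end{document}
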